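\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\Var}{\mathbf{Var}\,}
\newcommand{\Cov}{\mathbf{Cov}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\tG}{\widetilde G}

\begin{document}
\title{On the Limiting Laws for the Number of Zeros of Random Trigonometric and Littlewood Polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We adapt the interpolation by which Lytova found non-Gaussian limiting laws for Wigner matrices to zeros of random polynomials with i.i.d.\ coefficients. We study the number of real zeros of a trigonometric polynomial and the number of zeros of an algebraic polynomial in the unit disc. Gaussian coefficients are treated first. We then prove the central limit theorem for every centered law with finite fourth moment, random signs included. The fluctuation is the sum of a universal Gaussian term and an asymptotically independent weighted sum of squares of the coefficients. For heavier power tails the second term dominates and the limit is stable, so the exponent four is sharp.
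\end{abstract}

\section{Introduction}

Once the mean number of zeros of a random polynomial is known, one asks how this number fluctuates and whether the answer depends on the law of the coefficients. For real zeros of Kac polynomials the central limit theorem (CLT) with general coefficients goes back to Maslova \cite{Ma}; see \cite{NV} for extensions. A trigonometric polynomial of degree $n$ has of order $n$ real zeros. Their mean number \cite{Du,Fl} and local statistics \cite{IKM} are universal. For Gaussian coefficients the CLT was proved by Granville and Wigman \cite{GW}; see also \cite{AL,ADL}.

The variance, however, is not universal. Bally, Caramellino and Poly \cite{BCP} showed, under a smoothness condition on the law, that it involves the fourth cumulant. Do, H.~Nguyen and O.~Nguyen \cite{DNN} extended this to all laws with sufficiently many moments. These papers do not identify the limiting law, and to our knowledge the CLT has remained open for non-Gaussian coefficients. Every coefficient acts on all the zeros, and the number of zeros is a discontinuous function of the coefficients. The same question arises for complex zeros. Yakir \cite{Ya} proved that a typical Littlewood polynomial (one with coefficients $\pm1$) has $n/2+O(n^{9/10})$ zeros in the unit disc. We know of no limit theorem for this number.

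Our method comes from random matrix theory. Lytova \cite{Ly} studied $\mathrm{Tr}\,\varphi(M)A$ for a Wigner matrix $M$ by interpolating its characteristic function between given and Gaussian entries, a technique developed in \cite{KKP,LP}. In her setting one part of the statistic has derivatives that do not decay, so cumulants of all orders contribute. They add up to the law of a linear form in the entries, which appears in the limit next to an independent Gaussian term. We show that the number of zeros has the same structure, with a diagonal quadratic form in place of the linear one.

\medskip
Let $\xi_k$, $\xi_{k,j}$ be independent copies of a real random variable $\xi$ with $\E\xi=0$ and $\E\xi^2=1$. We treat three examples together.

\textit{1. Trigonometric polynomials.} $N_n$ is the number of distinct zeros in $[0,2\pi)$ of
\[
T(\theta)=\sum_{k=1}^n(\xi_{k,1}\cos k\theta+\xi_{k,2}\sin k\theta).
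\]

\textit{2. Cosine polynomials.} $N_n$ is the same number for $T(\theta)=\sum_{k=1}^n\xi_k\cos k\theta$.

\textit{3. Kac and Littlewood polynomials.} $N_n$ is the number of zeros of $P(z)=\sum_{k=1}^n\xi_kz^k$ in the unit disc, zeros on the circle being counted with weight $1/2$.

\medskip\noindent
The main result is Theorem \ref{t:clt}. It implies that if $\E\xi^4<\infty$, then in distribution
\begin{equation}\label{main}
\frac{N_n-\bar m n}{\sqrt n}\to\mathcal N\big(0,\ \sigma^2+(\E\xi^4-1)V\big).
\end{equation}
Here $\sigma>0$ depends on the example but not on the law of $\xi$. In the three examples $(\bar m,V)$ equals $(2/\sqrt3,\,2/15)$, $(2/\sqrt3,\,4/15)$ and $(1/2,\,1/12)$, respectively. No smoothness or symmetry of the law is assumed. Theorem \ref{t:stable} gives non-Gaussian limits when the tail exponent of $\xi$ lies in $(2,4)$.

Two further ideas are borrowed. We count zeros by a winding integral, a classical device; formulas of this kind are used for random fields in \cite{AP}. We also separate arithmetically generic points of the circle and expand characteristic functions there, as in \cite{KS,DNN,CN}. Because we split the singularity of the winding integral dyadically, only rough two-point estimates are needed.

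Section \ref{s:tech} collects notation and tools. Section \ref{s:gauss} deals with Gaussian coefficients. In Section \ref{s:red} we replace $N_n$ by a smooth statistic for general coefficients, and in Section \ref{s:law} we find the limiting laws. The estimates near the singularity are proved in Section \ref{s:aux}, which relies only on Section \ref{s:tech}.

\textit{Convention}: $\la\cdot\ra$ is the average over $\theta\in[0,2\pi)$, and $\|\theta\|$ is the distance from $\theta$ to $2\pi\mathbb Z$. We write $A\lesssim B$ if $|A|\le\mathrm{const}\cdot B$ with a constant independent of $n$. We fix a small $\delta>0$ and then a much smaller $\ep>0$. The letter $C$ in an exponent is an absolute constant, and $A\prec B$, or $A=O_\prec(B)$, means $A\lesssim n^{C\delta}B$. The letter $c$ denotes positive constants independent of $n$. A probability is \emph{overwhelming} if it is $1-O(n^{-D})$ for every $D$.

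\section{Definitions and Technical Means}\label{s:tech}

Index the coefficients by $\al=(k,j)$, $1\le k\le n$, $1\le j\le J$, where $J=2$ in Example 1 and $J=1$ otherwise. Put $u_\al=k/n$ and
\[
v_\al(\theta)=\Re\big((-i)^{j-1}w(u_\al)e^{ik\theta}\big),\qquad X(\theta)=n^{-1/2}\sum_\al\xi_\al v_\al(\theta).
\]
With $r=r(x)=(x_1^2+x_2^2)^{1/2}$, the vector $w$, a function $g$ and a constant $a$ are given by
\begin{align*}
&w(u)=(1,iu,-u^2),&&g(x)=(x_2^2-x_1x_3)/r^2,&&a=2&&\text{(Examples 1, 2)},\\
&w(u)=(1,-i,u,-iu),&&g(x)=(x_1x_3+x_2x_4)/r^2,&&a=1&&\text{(Example 3)}.
\end{align*}
Thus $X=n^{-1/2}(T,T'/n,T''/n^2)$ in Examples 1 and 2. In Example 3, $X$ lists the real and imaginary parts of $n^{-1/2}P(z)$ and $n^{-3/2}zP'(z)$ at $z=e^{i\theta}$. The polynomial vanishes identically with exponentially small probability, and we ignore this event.

\begin{proposition}\label{p:wind}
We have $N_n=an\la g(X)\ra$. Moreover $n|g(X)|=|\phi'|$, where $\phi(\theta)$ is the angle of the line spanned by $(X_1,X_2)$.
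\end{proposition}
\begin{proof}
The angle extends analytically across the common zeros of $X_1$ and $X_2$. Differentiation gives $\phi'=-ng(X)$ in Examples 1 and 2, and $\phi'=ng(X)$ in Example 3. In Examples 1 and 2 the line is vertical exactly at the zeros of $T$. At a zero $\theta_0$ of order $l$ we have $X_1/X_2\sim n(\theta-\theta_0)/l$, so the line always passes this position clockwise. Hence the total change of $\phi$ is $-\pi N_n$. In Example 3 the formula is the argument principle.
\end{proof}

Put $\Delta(\theta)=\min\{1,(n\|\theta\|)^{-1}\}$ and
\[
\Delta_1(\theta)=\sum_{m=1}^3\Delta(m\theta),\qquad\Delta_2(\theta,\theta')=\sum_{0<|m|+|m'|\le3}\Delta(m\theta+m'\theta').
\]
For a polynomial $p$, summation by parts gives
\begin{equation}\label{dir}
\frac1n\sum_{k=1}^np(k/n)e^{ik\theta}\lesssim\Delta(\theta),\qquad\text{and}\qquad\la\Delta\ra\lesssim\frac{\log n}n,\quad\la\Delta^2\ra\lesssim\frac1n .
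\end{equation}
By Bessel's inequality, for a vector function $b(\theta)$ and real numbers $z_\al$,
\begin{equation}\label{bes}
\sum_\al\la b\cdot v_\al\ra^2\lesssim\la|b|^2\ra,\qquad\Big\la\Big|\sum_\al z_\al v_\al\Big|^2\Big\ra\lesssim\sum_\al z_\al^2 .
\end{equation}
Let $B(u)=\frac12\Re\,w(u)w(u)^*$, so that $\la v_\al v_\al^T\ra=B(u_\al)$, and let $\Sigma=J\int_0^1B(u)du$. The components of $w$ are linearly independent over $\mathbb R$, so $\Sigma>0$. By (\ref{dir}), the covariance matrix of $X(\theta)$ is $\Sigma+O(\Delta_1(\theta))$.

Let $Y$ be centered Gaussian with covariance $\Sigma$, and put $\bar g(y)=\E g(Y+y)$. This function is smooth, because $g$ is locally integrable and grows at most linearly away from $r=0$. Let $m_u(s)$ be the mean of $g$ under the centered Gaussian law with covariance $\Sigma+sB(u)$. Conditioning on the first two coordinates gives
\[
m_u(s)=\Big(\frac{1/3+su^2/J}{1+s/J}\Big)^{1/2}\ \text{(Examples 1, 2)},\qquad m_u(s)=\frac{1/2+su}{1+s}\ \text{(Example 3)}.
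\]
Expanding $\bar g$ at the origin, we also have
\begin{equation}\label{mder}
m_u'(0)=\tfrac12\nabla^2\bar g(0)[B(u)],\qquad m_u''(0)=\tfrac1{16}\nabla^4\bar g(0)[w,w,\bar w,\bar w],\quad w=w(u).
\end{equation}
Define
\begin{equation}\label{Q}
\bar m=a\E g(Y),\quad\gamma(u)=am_u'(0),\quad V=J\int_0^1\gamma^2du,\quad Q=\sum_\al\gamma(u_\al)(\xi_\al^2-1).
\end{equation}
Then $\gamma(u)=(3u^2-1)/(J\sqrt3)$ in Examples 1 and 2, and $\gamma(u)=u-1/2$ in Example 3. This gives the values stated after (\ref{main}).

Let $\widehat\xi_\al$ be standard Gaussian variables, independent of each other and of the $\xi_\al$. Put $\xi_\al(s)=\sqrt s\,\xi_\al+\sqrt{1-s}\,\widehat\xi_\al$, and let $\partial_\al$ denote differentiation in the $\al$-th coefficient. We use the following known facts.

\begin{proposition}\label{p:facts}
(i) (\cite[Corollary 2.3]{Ly}, in its multivariate form.) If $F$ has bounded derivatives up to order four and $\kappa_3=\E\xi^3$, then
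\[
\E F(\xi)-\E F(\widehat\xi)=\frac{\kappa_3}4\int_0^1\sqrt s\sum_\al\E\,\partial_\al^3F(\xi(s))\,ds+O\Big(\E\xi^4\sum_\al\sup|\partial_\al^4F|\Big).
\]
(ii) (\cite{BBLM}.) Let $F$ be a function of independent variables, and let $F^\al$ be obtained by resampling the $\al$-th one. For $p\ge2$,
\[
\|F-\E F\|_p\le c_p\Big\|\Big(\sum_\al(F-F^\al)^2\Big)^{1/2}\Big\|_p .
\]
(iii) For a smooth function $F$ of a standard Gaussian vector, with derivatives of polynomial growth, $\Var F=\sum_{p\ge1}|\E\nabla^pF|^2/p!$. The total variation distance from $F$ to the normal law with the same mean and variance is at most \cite{Ch}
\[
2\sqrt5\,(\E|\nabla F|^4)^{1/4}(\E\|\nabla^2F\|_{op}^4)^{1/4}/\Var F .
\]
If $Z_s$ is centered Gaussian with covariance $S+sS'$, then $\frac d{ds}\E F(Z_s)=\frac12\E\nabla^2F(Z_s)[S']$.

\noindent(iv) (Esseen \cite{Es}.) For a random vector $Z\in\mathbb R^p$ and $t>0$,
\[
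\P(|Z|\le5t)\le c_p\,t^p\int_{|\omega|\le1/t}|\E e^{i\omega\cdot Z}|\,d\omega .
\]
\end{proposition}

\medskip\noindent\textit{Truncation.} Suppose that $\E|\xi|^q<\infty$, where $2<q\le4$, and put $K=n^{1/q}$. The variable $\xi\mathbf 1_{|\xi|\le K}$ has mean $e=o(K/n)$. With probability $|e|/(K+|e|)=o(1/n)$, independently, replace it by $-K\operatorname{sign}e$. The new variable is centered, has variance $1+o(1)$, and equals $\xi$ with probability $1-o(1/n)$. Divide it by its standard deviation.

With probability $1-o(1)$ this procedure leaves $N_n$ unchanged. On the same event it turns $Q$ into $(1+o(1))Q+o(1)$, because $\sum_\al\gamma(u_\al)=O(1)$. So in all proofs we assume that
\begin{equation}\label{trunc}
|\xi|\le2K,\qquad M_4:=\E\xi^4\lesssim K^4/n,\qquad\P(c\le|\xi-\xi'|\le1/c)\ge c,
\end{equation}
where $\xi'$ is an independent copy of $\xi$. Gaussian coefficients are not truncated. The estimates below hold for them with $q=4$, their tails taking the place of the first bound in (\ref{trunc}). How small $\delta$ and $\ep$ must be depends on $q$, and the choice is uniform on compact subsets of $(2,4)$.

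\medskip\noindent\textit{Cutoffs.} Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $L=\log n$. Let $\tau$ and $\tau_1$ be the largest powers of $2$ not exceeding $n^{-\delta}$ and $n^{-1/2-2\ep}$, respectively. Put
\[
g_t=g\cdot(1-\chi(r/t)),\qquad f=g_\tau\,\chi(|x|/L),\qquad h_t=(g_t-g_{2t})\,\chi(|x|/L).
\]
These functions are smooth and even, and $\nabla^pf\prec1$ for $p\le8$. Define
\[
G=an\la f(X)\ra,\quad\gamma_n(u)=\frac a2\,\E\nabla^2f(Y)[B(u)],\quad Q_n=\sum_\al\gamma_n(u_\al)(\xi_\al^2-1),\quad\tG=G-Q_n .
\]
Moving the derivatives onto the density of $Y$ shows that
\begin{equation}\label{fg}
\E\nabla^pf(Y)=\nabla^p\bar g(0)+O(\tau),\qquad p\le4 .
\end{equation}
In particular $\gamma_n-\gamma$ is a polynomial of bounded degree with coefficients $O(\tau)$, and
\begin{equation}\label{QQ}
\E(Q_n-Q)^2\lesssim\tau^2nM_4 .
\end{equation}

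Call $\theta$ \emph{regular} if $\|m\theta\|\ge n^{-1+12\ep}$ for $1\le m\le n^{4\ep}$. Call a pair $(\theta,\theta')$ \emph{regular} if $\|m\theta+m'\theta'\|\ge n^{-1+12\ep}$ for all nonzero $(m,m')\in\mathbb Z^2$ with $|m|,|m'|\le n^{4\ep}$. Divide the circle into equal arcs $I$ of length of order $n^{\ep-1}$. An arc is \emph{good} if all its points are regular, and \emph{bad} otherwise. There are $O(n^{C\ep})$ bad arcs. Put
\[
H_t=\frac{an}{2\pi}\sum_{I\ \mathrm{good}}\int_Ih_t(X(\theta))\,d\theta .
\]

\begin{lemma}\label{l:smooth}
Let the coefficients be $\xi_\al(s)$. Uniformly in $s\in[0,1]$ and $\al$:

(a) $|\nabla G|^2\prec n$, $\|\nabla^2G\|_{op}\prec1$, $\partial_\al^3G\prec n^{-1/2}$ and $\partial_\al^4G\prec n^{-1}$, for all values of the coefficients;

(b) $\E\nabla^pf(X(\theta))=\E\nabla^pf(Y)+O_\prec(\Delta_1(\theta)+M_4/n)$ for $p\le4$, and consequently
\[
\E G=an\E f(Y)+O_\prec(M_4),\qquad\E\,\partial_\al^2\tG\prec M_4/n;
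\]

(c) with overwhelming probability, $\partial_\al G\prec K$ and $\partial_\al^2\tG\prec K/\sqrt n$.
\end{lemma}
\begin{proof}
We have
\begin{equation}\label{der}
\partial_{\al_1}\cdots\partial_{\al_p}G=an^{1-p/2}\la\nabla^pf(X)[v_{\al_1},\dots,v_{\al_p}]\ra,
\end{equation}
which together with (\ref{bes}) gives (a).

For (b), apply Proposition \ref{p:facts}(i) to $\nabla^pf(X(\theta))$, with the law of $\xi(s)$ as the law of the coefficients. By (\ref{dir}), $n^{-1}\sum_\al v_\al^{\otimes3}=O(\Delta_1)$, and $|\kappa_3|\lesssim M_4^{1/2}\lesssim n^{1/2}$. So the main term is $\prec\Delta_1$ and the remainder is $\prec M_4/n$. By Proposition \ref{p:facts}(iii), changing the covariance of the resulting Gaussian vector to $\Sigma$ costs $O_\prec(\Delta_1)$. The two consequences follow from (\ref{der}) and (\ref{dir}).

For (c), note that $n^{-1/2}\partial_\al G$ and $\partial_\al^2G$ both have the form $F=\la\psi(X(\theta),\theta)\ra$ with $\nabla_x\psi\prec1$ and $\nabla_x^2\psi\prec1$. Hence $|\nabla F|^2\prec1/n$ by (\ref{bes}), and $\partial_\beta^2F\prec1/n$. If $\eta_\beta$ is the change of the $\beta$-th coefficient under resampling, Taylor's formula gives
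\[
\sum_\beta(F-F^\beta)^2\prec\max_\beta\eta_\beta^2\cdot\Big(\frac1n+\frac1{n^2}\sum_\beta\eta_\beta^2\Big).
\]
All moments of $K^{-1}\max|\eta_\beta|$ and of $n^{-1}\sum\eta_\beta^2$ are bounded. Proposition \ref{p:facts}(ii) therefore gives $\|F-\E F\|_p\prec K/\sqrt n$ for every $p$, with an exponent $C$ independent of $p$. By (b), $\la v_\al\ra=0$ and $M_4\lesssim K^2$, we have $\E\,\partial_\al G\prec K$ and $\E\,\partial^2_\al\tG\prec K/\sqrt n$. Markov's inequality completes the proof.
\end{proof}

\section{The Gaussian case}\label{s:gauss}

Let $Y(\rho)$, $\rho\in\mathbb R$, be the centered stationary Gaussian process with
\[
\E Y(0)Y(\rho)^T=\frac J2\Re\int_0^1w(u)w(u)^*e^{-iu\rho}du,
\]
and put
\[
v(t)=\frac{a^2}{\pi J}\int_{\mathbb R}\Cov\big(g_t(Y(0)),g_t(Y(\rho))\big)\,d\rho .
\]

\begin{theorem}\label{t:gauss}
The limit $v_0=\lim_{l\to\infty}v(2^{-l})$ exists, and $\sigma^2:=v_0-2V$ is positive. For Gaussian coefficients, $(\tG-\E\tG)/\sqrt n$ converges in distribution to $\mathcal N(0,\sigma^2)$.
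\end{theorem}
\begin{proof}
\textit{The variance at a given cutoff.} Put $v_n(t)=n^{-1}\Var\big(an\la g_t(X)\ra\big)$. We claim that
\begin{equation}\label{vn}
v_n(t)-v(t)\lesssim t^{-C}n^{-1/4},\qquad0<t<1 .
\end{equation}
We have $\nabla^pg_t\lesssim t^{-1-p}(1+|x|)$. By Proposition \ref{p:facts}(iii), the covariance of $g_t(X(\theta))$ and $g_t(X(\theta'))$ is a Lipschitz function of the joint covariance matrix, with constant $O(t^{-C})$. It is also $O(t^{-C}|\Gamma|^2)$, where $\Gamma=\E X(\theta)X(\theta')^T$. Indeed, the term linear in $\Gamma$ vanishes because $g_t$ is even. The same bounds hold for $Y(\rho)$.

The matrix $\Gamma$ is the sum of a term $O(\Delta(\theta-\theta'))$ and a term $O(\Delta(\theta+\theta'))$. The second is absent for $J=2$. Let $R=n^{1/4}$, and consider the strip $\|\theta-\theta'\|\le R/n$ and, for $J=1$, also the strip $\|\theta+\theta'\|\le R/n$. Pairs outside these strips contribute $O(t^{-C}/R)$ to $v_n(t)$. The range $|\rho|>R$ contributes as little to $v(t)$. For $J=1$ the two strips contribute equally, since $g_t(X(-\theta))=g_t(X(\theta))$.

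In the first strip, if $\|2\theta\|\ge n^{-1/2}$, the joint covariance of $(X(\theta),X(\theta'))$ is that of $(Y(0),Y(n(\theta'-\theta)))$ up to $O(n^{-1/2})$. This error and the remaining values of $\theta$, which include the intersection of the strips, contribute $O(t^{-C}Rn^{-1/2})$. This proves (\ref{vn}).

\textit{Removal of the cutoff.} Given a small dyadic $t$, choose $n$ for which $\tau=t$. The variable $an\la(g_{t/2}-g_t)(X)\ra$ differs from $H_{t/2}$ by the contributions of the bad arcs and of $|X|>L$. Both are $O_\prec(1)$ in $L^2$. By Lemma \ref{l:H},
\[
|v_n(t/2)^{1/2}-v_n(t)^{1/2}|\lesssim t^{1/4}.
\]
For small $\delta$, (\ref{vn}) yields the same bound with $v$ in place of $v_n$. Hence $v_0$ exists. Using (\ref{vn}) again, $n^{-1}\Var G\to v_0$.

Gaussian integration by parts and Lemma \ref{l:smooth}(b) give
\[
\Cov(\tG,Q_n)=\sum_\al\gamma_n(u_\al)\,\E\,\partial_\al^2\tG\prec1 .
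\]
Since $n^{-1}\Var Q_n\to2V$, we obtain $n^{-1}\Var\tG\to v_0-2V$.

\textit{Positivity.} Take four indices with $j=1$ and $k_1+k_2=k_3+k_4$, such that no other relation $k_1\pm k_2\pm k_3\pm k_4=0$ holds. By (\ref{der}), Lemma \ref{l:smooth}(b) and (\ref{fg}), uniformly in the indices,
\[
\E\,\partial_{\al_1}\cdots\partial_{\al_4}\tG=\frac a{8n}\Big(\Re\nabla^4\bar g(0)\big[w(u_{\al_1}),w(u_{\al_2}),\bar w(u_{\al_3}),\bar w(u_{\al_4})\big]+o(1)\Big).
\]
By (\ref{mder}), the polynomial on the right equals $16m_0''(0)\ne0$ at the origin. So the left side is at least $c/n$ in absolute value for at least $cn^3$ quadruples. The term $p=4$ in Proposition \ref{p:facts}(iii) now gives $\Var\tG\ge cn$.

\textit{Normality.} By Lemma \ref{l:smooth}(a), $\E|\nabla\tG|^4\prec n^2$ and $\|\nabla^2\tG\|_{op}\prec1$. The total variation bound in Proposition \ref{p:facts}(iii) is therefore $O_\prec(n^{-1/2})$.
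\end{proof}

\section{Approximation of $N_n$ in the general case}\label{s:red}

\begin{theorem}\label{t:red}
Assume (\ref{trunc}). There is $c>0$ such that
\begin{equation}\label{red1}
N_n-\bar mn=G-\E G+O_{\P}(n^{2/q-c}).
\end{equation}
If $q<4$, then also
\begin{equation}\label{red2}
N_n-\bar mn=Q+O_{\P}(n^{2/q-c}).
\end{equation}
The constant $c$ can be chosen uniformly for $q$ in compact subsets of $(2,4)$.
\end{theorem}

\begin{remark}
The way multiple zeros and zeros on the unit circle are counted does not matter. They occur only where $r(X)=0$, hence on the arcs counted by $\mathcal M$ in the proof below. On the event $\Omega$ of Lemma \ref{l:arcs}, each such arc carries $O(n^\ep)$ of them, with multiplicity. So their total number is $o_{\P}(\sqrt n)$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{t:red}]
Sums over $t$ run over the powers of $2$ in $[\tau_1,\tau/2]$. For $|x|\le L$ we have
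\[
g=f+\sum_th_t+g\,\chi(r/\tau_1).
\]
Let $\mathcal M$ be the number of arcs that are bad or satisfy $\min_Ir(X)\le2\tau_1$. By Proposition \ref{p:wind} and Lemma \ref{l:arcs},
\[
N_n-G-\sum_tH_t\lesssim n^\ep\mathcal M\quad\text{on }\Omega,\qquad\E\,\mathcal M\mathbf 1_\Omega\lesssim n^{C\ep}+nL\tau_1\lesssim Ln^{1/2-2\ep}.
\]
By Lemma \ref{l:H} and $nM_4\lesssim K^4$,
\[
\sum_tH_t=an\sum_t\E h_t(Y)+O_{\P}(n^{C\ep}\tau^{1/2}K^2).
\]
Furthermore $\sum_t\E h_t(Y)=\E g(Y)-\E f(Y)+O(\tau_1)$, and $an\E f(Y)=\E G+O_\prec(K^4/n)$ by Lemma \ref{l:smooth}(b). Since $K^2=n^{2/q}\ge\sqrt n$ and $K^2/n=n^{2/q-1}$, all the errors are $O_{\P}(n^{2/q-c})$ when $\delta$ and $\ep/\delta$ are small. This proves (\ref{red1}).

For (\ref{red2}), let $A_\al$ be the supremum of $|\partial_\al^2\tG|$ over $|\xi_\al|\le2K$, the other coefficients being fixed. It is independent of $\xi_\al$, and $\E A_\al^2\prec K^2/n$ by Lemma \ref{l:smooth}(a),(c). Expand $\tG$ in $\xi_\al$ at $\xi_\al=0$ and apply the Efron--Stein inequality:
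\[
\Var\tG\lesssim\sum_\al\Big(\E\big(\partial_\al\tG|_{\xi_\al=0}\big)^2+M_4\E A_\al^2\Big)\lesssim\E|\nabla\tG|^2+M_4\sum_\al\E A_\al^2\prec n+K^6/n .
\]
For $2<q<4$ the right side is smaller than $K^4$ by a power of $n$. Together with (\ref{QQ}) and (\ref{red1}), this gives (\ref{red2}).
\end{proof}

\section{Limiting probability laws for $N_n$}\label{s:law}

\begin{theorem}\label{t:clt}
Let $\E\xi=0$, $\E\xi^2=1$ and $\E\xi^4<\infty$. In each of Examples 1--3, with $\bar m,V,Q$ as in (\ref{Q}) and $\sigma>0$ as in Theorem \ref{t:gauss},
\[
\Big(\frac{N_n-\bar mn-Q}{\sqrt n},\ \frac Q{\sqrt n}\Big)\to\Big(\sigma Z_1,\ \sqrt{(\E\xi^4-1)V}\,Z_2\Big)
\]
in distribution, where $Z_1$ and $Z_2$ are independent standard Gaussian variables. In particular (\ref{main}) holds.
\end{theorem}

\begin{theorem}\label{t:stable}
Let $\E\xi=0$, $\E\xi^2=1$, and suppose that $y^p\,\P(\xi^2>y)\to\ell>0$ as $y\to\infty$, where $1<p<2$. Then $n^{-1/p}(N_n-\bar mn)$ converges in distribution to the $p$-stable variable $S$ with
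\[
\ln\E e^{ixS}=J\ell\int_0^1\!\!\int_0^\infty\big(e^{ix\gamma(u)y}-1-ix\gamma(u)y\big)\,p\,y^{-p-1}\,dy\,du .
\]
\end{theorem}

\begin{remark}
In Example 1, the case of Gaussian $\xi$ identifies $\sigma^2+4/15$ with the constant $c_G\approx0.558$ of \cite{GW}. The variance of the limit in (\ref{main}) is then $c_G+\frac2{15}(\E\xi^4-3)$, in agreement with \cite{BCP,DNN}. We prove convergence in distribution only, and do not claim that $n^{-1}\Var N_n$ converges under four moments.
\end{remark}

\begin{remark}
For random signs $Q=0$. Hence the number of zeros of a uniformly chosen Littlewood polynomial in the unit disc is asymptotically normal, with center $n/2$ and variance $\sigma^2n$, where $\sigma>0$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{t:clt}]
Assume (\ref{trunc}) with $q=4$, so that $K=n^{1/4}$ and $M_4\lesssim1$. Fix real $x,y$, write $\gamma_\al=\gamma_n(u_\al)$ and $b=an\E f(Y)$, and put
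\[
\Phi=e^{ix(\tG-b)/\sqrt n},\qquad e_\al=e^{iy\gamma_\al(\xi_\al^2-1)/\sqrt n},\qquad W=\prod_\al e_\al,\qquad Z(s)=\E\,W\Phi(\xi(s)).
\]
The interpolation acts on $\tG$ only. The factor $W=e^{iyQ_n/\sqrt n}$ keeps the original coefficients, so all cumulants of $Q_n$ are retained exactly. We will show that
\begin{equation}\label{Zp}
Z'(s)\prec s^{-1/2}n^{-1/4}.
\end{equation}
This suffices. Indeed, $Z(0)=\E W\cdot\E\Phi(\widehat\xi)$, and $\E\Phi(\widehat\xi)\to e^{-\sigma^2x^2/2}$ by Theorem \ref{t:gauss} and Lemma \ref{l:smooth}(b). By (\ref{QQ}) and the classical CLT for $Q$, $\E W\to e^{-(\E\xi^4-1)Vy^2/2}$, where $\E\xi^4$ refers to the original law. Finally, by (\ref{red1}), (\ref{QQ}) and Lemma \ref{l:smooth}(b),
\[
N_n-\bar mn-Q=\tG-b+o_{\P}(\sqrt n).
\]

To prove (\ref{Zp}), we first bound the derivatives of $\Phi$ at $\xi(s)$. Below, $\sup_\al$ denotes the supremum over $|\xi_\al|\le2K$ with all other variables fixed. Such a supremum is independent of $\xi_\al$. Put
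\[
A'_\al=\sup\nolimits_\al|\partial_\al\tG|,\qquad A''_\al=\sup\nolimits_\al|\partial_\al^2\tG| .
\]
By Lemma \ref{l:smooth}, with overwhelming probability $A''_\al\prec n^{-1/4}$ and $A'_\al\prec|\partial_\al G|+|\xi_\al(s)|+1$. Hence, again with overwhelming probability,
\begin{equation}\label{AA}
\max_\al A''_\al\prec n^{-1/4},\qquad\max_\al A'_\al\prec n^{1/4},\qquad\sum_\al(A'_\al)^2\prec n .
\end{equation}
All moments of these quantities are polynomially bounded in $n$, so the exceptional event is negligible in expectations. Let $D_l=\sum_\al\E\sup_\al|\partial_\al^l\Phi|$. The chain rule, (\ref{AA}) and Lemma \ref{l:smooth}(a) give
\begin{equation}\label{DD}
D_1\prec n^{1/2},\qquad D_2\prec n^{1/4},\qquad D_3\prec1,\qquad D_4\prec n^{-1/2}.
\end{equation}
For instance, the terms of $\partial_\al^4\Phi$ are, up to a factor $n^{C\delta}$, bounded by
\[
n^{-3/2},\quad A'_\al n^{-3/2},\quad(A''_\al)^2n^{-1},\quad(A'_\al)^2A''_\al n^{-3/2},\quad(A'_\al)^4n^{-2}.
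\]

Let $F_\al(t)$ be $\partial_\al\Phi(\xi(s))$ with $\xi_\al$ replaced by $t$. Differentiating $Z$ and integrating by parts in $\widehat\xi_\al$, we find
\begin{equation}\label{Zd}
2\sqrt s\,Z'(s)=\sum_\al\E\,W\big(\xi_\al F_\al(\xi_\al)-F_\al'(\xi_\al)\big).
\end{equation}
For $|t|\le2K$, Taylor's formula gives
\[
tF_\al(t)-F'_\al(t)=tF_\al(0)+(t^2-1)F'_\al(0)+(t^3/2-t)F''_\al(0)+O\big((1+t^4)\sup\nolimits_\al|\partial_\al^4\Phi|\big).
\]
Since $\E|\xi|^5\lesssim n^{1/4}$,
\begin{gather*}
\E\,e_\al\xi_\al=iy\gamma_\al\kappa_3n^{-1/2}+O(n^{-3/4}),\qquad\E\,e_\al(\xi_\al^2-1)=O(n^{-1/2}),\\
\E\,e_\al(\xi_\al^3/2-\xi_\al)=\kappa_3/2+O(n^{-1/4}).
\end{gather*}
Put $W_\al=W/e_\al$, which is independent of $\xi_\al$. Then (\ref{Zd}) equals
\[
\frac{iy\kappa_3}{\sqrt n}\sum_\al\gamma_\al\E\,W_\al F_\al(0)+\frac{\kappa_3}2\sum_\al\E\,W_\al F''_\al(0)+O\big(n^{-3/4}D_1+n^{-1/2}D_2+n^{-1/4}D_3+D_4\big).
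\]
Next replace $W_\al F_\al(0)$ by $WF_\al(\xi_\al)$, and $W_\al F_\al''(0)$ by $WF''_\al(\xi_\al)$. The additional error is
\[
O\big(n^{-1/2}(D_2+n^{-1/2}D_1)+D_4+n^{-1/2}D_3\big).
\]
By (\ref{DD}), all the errors are $O_\prec(n^{-1/4})$. Therefore
\begin{equation}\label{last}
\sqrt s\,Z'(s)\prec n^{-1/2}\,\E\Big|\sum_\al\gamma_\al\partial_\al\Phi\Big|+\E\Big|\sum_\al\partial_\al^3\Phi\Big|+n^{-1/4}.
\end{equation}

The two sums are small because of cancellation. The functions $v_\al$ and $v_\al^{\otimes3}$ contain only the frequencies $\pm k$ and $\pm3k$. So (\ref{dir}) gives
\[
\Big\la\Big|\sum_\al\gamma_\al v_\al\Big|\Big\ra+\Big\la\Big|\sum_\al v_\al^{\otimes3}\Big|\Big\ra\lesssim\log n .
\]
By (\ref{der}), $\sum_\al\gamma_\al\partial_\al G\prec n^{1/2}$ and $\sum_\al\partial_\al^3G\prec n^{-1/2}$. Also $\E|\sum_\al\gamma_\al^2\xi_\al(s)|\lesssim n^{1/2}$. Hence the first term in (\ref{last}) is $O_\prec(n^{-1/2})$. For the second term, the chain rule gives
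\[
\sum_\al\partial_\al^3\Phi\lesssim n^{-1/2}\Big|\sum_\al\partial_\al^3G\Big|+n^{-1}\sum_\al A'_\al A''_\al+n^{-3/2}\sum_\al(A'_\al)^3 .
\]
By (\ref{AA}) its expectation is $O_\prec(n^{-1/4})$. This proves (\ref{Zp}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:stable}]
We have $\E|\xi|^q<\infty$ for every $q<2p$. Choose $q$ so close to $2p$ that $2/q-c<1/p$ in (\ref{red2}). It remains to find the limit of $n^{-1/p}Q$ for the original coefficients. The variable $\xi^2-1$ is centered and lies in the normal domain of attraction of a $p$-stable law. So, locally uniformly in $x$,
\[
n\ln\E e^{ix(\xi^2-1)n^{-1/p}}\to\ell\int_0^\infty(e^{ixy}-1-ixy)\,p\,y^{-p-1}dy .
\]
Replace $x$ by $x\gamma(u_\al)$, divide by $n$, and sum over $\al$.
\end{proof}

\section{Auxiliary results}\label{s:aux}

We assume (\ref{trunc}), or that the coefficients are Gaussian. Put
\[
\Psi_{\theta\theta'}(\omega,\omega')=\E e^{i\omega\cdot X(\theta)+i\omega'\cdot X(\theta')},\qquad\Psi_\theta(\omega)=\E e^{i\omega\cdot X(\theta)}.
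\]

\begin{lemma}\label{l:cf}
If $(\theta,\theta')$ is regular and $|\omega|,|\omega'|\le n^{1/2+3\ep}$, then
\[
|\Psi_{\theta\theta'}(\omega,\omega')|\le\exp\big(-c\min\{|\omega|^2+|\omega'|^2,\,n\}\big).
\]
If $\theta$ is regular, the same bound with $\omega'=0$ holds for $\Psi_\theta(\omega)$.
\end{lemma}
\begin{proof}
Let $\zeta=\xi-\xi'$, and let $\mathcal E$ be the event $c\le|\zeta|\le1/c$ from (\ref{trunc}). Since $|\E e^{is\xi}|^2=\E\cos s\zeta$,
\begin{equation}\label{cf}
|\E e^{is\xi}|\le\exp\big(-\tfrac12\E\,\mathbf 1_{\mathcal E}(1-\cos s\zeta)\big).
\end{equation}
In particular $|\E e^{is\xi}|\le e^{-cs^2}$ for small $s$. For a regular pair, $(X(\theta),X(\theta'))$ has covariance $\Sigma\oplus\Sigma+o(1)$. This proves the bound when $|\omega|+|\omega'|\le c\sqrt n$.

Otherwise put $\lambda=\omega/\sqrt n$ and $\lambda'=\omega'/\sqrt n$. For $\zeta$ as in $\mathcal E$, define
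\[
F(u,\vartheta,\vartheta')=1-\cos\Big(\zeta\Re\big(\lambda\cdot w(u)e^{i\vartheta}+\lambda'\cdot w(u)e^{i\vartheta'}\big)\Big).
\]
Apply (\ref{cf}) to the coefficients with $j=1$. It is then enough to show that $n^{-1}\sum_kF(k/n,k\theta,k\theta')\ge c$.

The function $F$ has Lipschitz constant $O(n^{3\ep})$. Replace it by its Fej\'er mean of degree $\lfloor n^{4\ep}\rfloor$ in $\vartheta$ and $\vartheta'$, with uniform error $o(1)$. By summation by parts and regularity, each of the $O(n^{8\ep})$ nonconstant Fourier modes contributes $O(n^{3\ep-12\ep})$ to the average over $k$. The constant mode contributes
\[
\int_0^1\big(1-\mathcal J(\zeta|\lambda\cdot w(u)|)\,\mathcal J(\zeta|\lambda'\cdot w(u)|)\big)\,du+o(1),
\]
where $\mathcal J$ is the Bessel function of order zero. Suppose, say, that $|\lambda|\ge c$. Since $\Sigma>0$ and $w$ is bounded, $|\lambda\cdot w(u)|\ge c$ on a set of $u$ of measure at least $c$. As $\sup_{|s|\ge c}|\mathcal J(s)|<1$, the integral is bounded away from zero. For $\Psi_\theta$ the argument involves only the modes in $\vartheta$.
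\end{proof}

\begin{lemma}\label{l:arcs}
Let $\Theta_I=n\int_I|g(X)|d\theta$. Then $\Theta_I\le2\pi n$. There is an event $\Omega$ with $\P(\Omega^c)\lesssim n^{-10}$ on which $\sup|X|\le L$ and, for every arc $I$, both $\Theta_I$ and the number of zeros of $X_1$ in $I$, with multiplicity, are $O(n^\ep)$. For good $I$ and $\tau_1\le t\le\tau$,
\begin{equation}\label{hit}
\P\big(\Omega,\ \min\nolimits_Ir(X)\le4t\big)\lesssim n^\ep Lt .
\end{equation}
\end{lemma}
\begin{proof}
Bernstein's inequality for sums, applied on a fine grid, gives $\sup|X|\le L$ with overwhelming probability. On this event $|dX/d\theta|\le nL$, because $X$ is a trigonometric polynomial of degree $n$.

By Proposition \ref{p:wind}, $\Theta_I$ is the total variation of $\phi$ on $I$. Hence $\Theta_I=\int_0^\pi\nu_I(y)dy$, where $\nu_I(y)$ counts the $\theta\in I$ with $\phi(\theta)\equiv y\pmod\pi$. These points are zeros of $p_y=X_1\sin y-X_2\cos y$, so $\nu_I(y)\le2n$ for almost all $y$.

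Fix $y$. Choose $40$ points $\theta_l$ within distance $O(n^{\ep-1})$ of $I$, such that $\|2\theta_l\|$ and $\|\theta_l\pm\theta_{l'}\|$, $l\ne l'$, are all at least $n^{\ep-1}$. By (\ref{dir}), the covariance matrix of the vector $(p_y(\theta_l))_l$ is bounded below, uniformly in $y$. By (\ref{cf}), its characteristic function is at most $e^{-c|\omega|^2}$ for $|\omega|\le c\sqrt n$. Proposition \ref{p:facts}(iv) gives
\[
\P\big(\max\nolimits_l|p_y(\theta_l)|\le n^{-1/2}\big)\lesssim n^{-20}.
\]
Suppose that $|p_y(\theta_l)|>n^{-1/2}$ and $\sup|X|\le L$. Then $|p_y(z)|\le Le^{n|\operatorname{Im}z|}$ for complex $z$. Jensen's formula on a disc of radius $O(n^{\ep-1})$ centered at $\theta_l$ shows that $p_y$ has at most $c_1n^\ep$ zeros in $I$, for some constant $c_1$.

Taking $y=\pi/2$ gives the assertion about $X_1$. Integrating over $y$ gives $\E(\Theta_I-\pi c_1n^\ep)_+\lesssim n^{-19}$. Markov's inequality and a union bound over the arcs now produce $\Omega$.

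Finally, Lemma \ref{l:cf} and Proposition \ref{p:facts}(iv) give $\P(r(X(\theta))\le5t)\lesssim t^2$ for regular $\theta$ and $t\ge\tau_1$. On the event in (\ref{hit}), we have $r(X)\le5t$ on a subinterval of $I$ of length $t/(nL)$. By Markov's inequality, that event has probability $\lesssim(nL/t)\,|I|\,t^2$.
\end{proof}

\begin{lemma}\label{l:H}
Uniformly in $\tau_1\le t\le\tau$,
\[
\Var H_t\lesssim n^{1+C\ep}M_4\,t,\qquad\E H_t=an\,\E h_t(Y)+O\big(n^{C\ep}\,t\,(nM_4)^{1/2}\big).
\]
\end{lemma}
\begin{proof}
Write $h=h_t$ and $U_I=n\int_Ih(X)d\theta$. Then $|U_I|\le\Theta_I$, and $U_I=0$ unless $\min_Ir(X)\le4t$. By Lemma \ref{l:arcs}, $\E U_I^2\lesssim n^{3\ep}Lt$ for good $I$.

Call two good arcs $I,I'$ \emph{resonant} if $I\times I'$ contains a pair that is not regular. Both integers $m,m'$ in the violated condition are then nonzero. Hence each good arc is resonant with $O(n^{C\ep})$ arcs. By the Schwarz inequality, the resonant pairs contribute $O(n^{1+C\ep}t)$ to $\Var H_t$.

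The other pairs of good arcs contain only regular pairs $(\theta,\theta')$. Write $h(x)=\int\widehat h(\omega)e^{i\omega\cdot x}d\omega$. The support of $h$ has volume $O(t^2L^2)$, and $\nabla^Dh\lesssim Lt^{-1-D}$. Therefore, for every $D$,
\begin{equation}\label{hat}
\widehat h(\omega)\lesssim L^3t\,(1+t|\omega|)^{-D}.
\end{equation}
We have
\[
\Cov\big(h(X(\theta)),h(X(\theta'))\big)=\iint\widehat h(\omega)\widehat h(\omega')\big(\Psi_{\theta\theta'}(\omega,\omega')-\Psi_\theta(\omega)\Psi_{\theta'}(\omega')\big)d\omega\,d\omega' .
\]
The region where $\max(|\omega|,|\omega'|)$ exceeds $n^{1/2+3\ep}$ contributes less than any power of $1/n$, by (\ref{hat}). So does the region where this maximum lies between $n^\ep$ and $n^{1/2+3\ep}$, by Lemma \ref{l:cf}.

For $|\omega|,|\omega'|\le n^\ep$ we use
\[
\ln\E e^{is\xi}=-s^2/2-i\kappa_3s^3/6+O(M_4s^4),\qquad\kappa_3^2\le M_4 ,
\]
valid for small $s$. The quadratic and cubic terms are summed over $\al$ by (\ref{dir}). With $\Psi(\omega)=e^{-\omega\cdot\Sigma\omega/2}$ and $\Gamma=\E X(\theta)X(\theta')^T=O(\Delta_2)$, we get
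\begin{align}
\Psi_\theta(\omega)&=\Psi(\omega)+O\big(n^{C\ep}(\Delta_1+(M_4/n)^{1/2})\big),\label{one}\\
\ln\frac{\Psi_{\theta\theta'}(\omega,\omega')}{\Psi_\theta(\omega)\Psi_{\theta'}(\omega')}&=-\omega\cdot\Gamma\omega'+O\big(n^{3\ep}(M_4/n)^{1/2}\Delta_2+n^{4\ep}M_4/n\big).\notag
\end{align}
The right side of the second formula is $o(1)$, since $\Delta_2\lesssim n^{-12\ep}$ for regular pairs and $M_4/n\lesssim n^{4/q-2}$. Consequently
\[
\Psi_{\theta\theta'}(\omega,\omega')-\Psi_\theta(\omega)\Psi_{\theta'}(\omega')=-\Psi(\omega)\Psi(\omega')\,\omega\cdot\Gamma\omega'+O\big(n^{C\ep}(\Delta_2^2+M_4/n)\big).
\]
The first term on the right integrates to zero against $\widehat h(\omega)\widehat h(\omega')$, because $\widehat h$ is even. By (\ref{hat}), the covariance is thus $O(n^{C\ep}t^2(\Delta_2^2+M_4/n))$. Multiplying by $n^2$, integrating over $\theta$ and $\theta'$, and using (\ref{dir}), we obtain $O(n^{1+C\ep}M_4t^2)$. This proves the variance bound.

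In the same way, (\ref{hat}), Lemma \ref{l:cf} and (\ref{one}) give, for regular $\theta$,
\[
\E h(X(\theta))-\E h(Y)\lesssim n^{C\ep}t\,\big(\Delta_1(\theta)+(M_4/n)^{1/2}\big).
\]
Integrate this over the good arcs. The bad arcs have total length $O(n^{C\ep-1})$, and $\E h(Y)=O(t)$. The formula for $\E H_t$ follows.
\end{proof}

\end{document}
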